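# Skein modules of closed 3-manifolds without tameness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Detcherry, Kalfagianni and Sikora bounded the dimension of the Kauffman bracket skein module of a closed 3-manifold above and below in terms of its $SL_2(\mathbb C)$-character scheme, assuming that the skein module is tame. We prove a lower bound for every closed oriented 3-manifold: the dimension is at least the number of isolated characters, counted with multiplicity. We also prove a Dehn surgery formula for the dimension and use it to show that the upper bound fails without tameness. The 4-surgery on the figure-eight knot has five characters, all reduced, but its skein module has dimension seven. This disproves the conjecture identifying the skein module with degree zero Abouzaid–Manolescu homology.

## 1. Introduction

All 3-manifolds are compact, connected and oriented. Put $G=SL_2(\mathbb C)$, $R=\mathbb C[A^{\pm1}]$ and $h=A+1$. Let $S_R(M)$ be the Kauffman bracket skein module over $R$, and let $S(M)=S_R(M)\otimes_R\mathbb C(A)$. For closed $M$, the dimension of $S(M)$ is finite [GJS]. It equals the dimension of the skein module over $\mathbb Q(A)$.

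Let $\mathcal X(M)$ be the $G$-character scheme and $X(M)$ its set of closed points. If $\chi\in X(M)$ is isolated, its local ring $\mathcal O_\chi$ has finite dimension $m_\chi$, the *multiplicity* of $\chi$.

### Previous results

Call $M$ *tame* if its skein module over $\mathbb Q[A^{\pm1}]$ is a direct sum of cyclic modules and, for some odd $N$, has no torsion by the $2N$-th cyclotomic polynomial. The main theorem of Detcherry–Kalfagianni–Sikora [DKS, Theorem 1.1] says that a closed tame $M$ satisfies
$$|X(M)|\le \dim S(M)\le \dim_{\mathbb C}\mathbb C[\mathcal X(M)].\tag{1}$$

The right-hand inequality is now known to be an equality for tame $M$. This is due to Farajzadeh-Tehrani, Frohman and Kania-Bartoszyńska [FFK] for homology spheres, and to Kitaeff [Ki] in general. Kitaeff's results also give $\dim S(M)\ge\dim\mathbb C[\mathcal X(M)]$ for almost all surgeries on knots satisfying a finite generation condition, such as two-bridge knots.

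These proofs pass through roots of unity and need a finiteness hypothesis to return to generic $A$. Tameness has been verified only for special families [DKS, DKS2]. The best general lower bound I know is $\dim S(M)\ge1$ for rational homology spheres [DKS]. General upper bounds in terms of Heegaard diagrams are given in [Be].

Two conjectures address arbitrary closed $M$.

* [DKS, §10] conjectures that $\dim S(M)$ is at least the number of isolated reduced characters.
* [GJS, §6.3] and [GS, Conjecture D] conjecture that $\dim S(M)$ is the rank of the Abouzaid–Manolescu group $HP^0_\#(M)$ of [AM].

We prove a strengthening of the first and disprove the second.

### New results

**Theorem A.** *For every closed 3-manifold $M$,*
$$\dim S(M)\ \ge\sum_{\chi\text{ isolated}}m_\chi .$$
*More precisely, links whose trace functions are linearly independent in $\bigoplus_\chi\mathcal O_\chi$ are linearly independent in $S(M)$. In particular, if $X(M)$ is finite, for example if $M$ is irreducible and non-Haken, then*
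$$\dim S(M)\ge\dim_{\mathbb C}\mathbb C[\mathcal X(M)]\ge |X(M)|.$$

**Corollary.** *Every closed hyperbolic 3-manifold has $\dim S(M)\ge 2\,|H^1(M;\mathbb Z/2)|$.*

For closed hyperbolic manifolds, this proves the non-vanishing conjecture of [DKS] and answers their question whether $\dim S(M)\ge2$.

**Theorem B.** *Let $E$ be a 3-manifold whose boundary is a torus, and let $\Gamma=H_1(\partial E;\mathbb Z)$. There are a continuous piecewise linear function $\nu$ on $\Gamma\otimes\mathbb R$ with $\nu(t\gamma)=|t|\nu(\gamma)$, and a function $c$ on $\Gamma/2\Gamma$, such that every Dehn filling satisfies*
$$\dim S(E(\gamma))=\nu(\gamma)+c(\gamma\bmod 2)+\kappa(\gamma),\qquad \kappa(\gamma)\ge0 .$$
*The term $\kappa(\gamma)$ vanishes for all but finitely many primitive $\gamma$. It also vanishes whenever $-2$ is not an eigenvalue of the curve $\gamma$ acting on $S(E)$.*

**Theorem C.** *Let $M$ be the $4$-surgery on the figure-eight knot. Then*
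$$\dim S(M)=7,\qquad \dim_{\mathbb C}\mathbb C[\mathcal X(M)]=|X(M)|=5,\qquad \operatorname{rank}HP^0_\#(M)\le5 .$$

Thus, when $X(M)$ is finite, the lower bound in (1) always holds, even with multiplicities. The upper bound can fail, even for an irreducible manifold with reduced character scheme.

Sections 2–4 prove Theorem A. They show that near an isolated character, every classical dependence among the handle slide relations lifts to an exact dependence among skeins. Sections 5–6 prove Theorems B and C.

## 2. Handle slides and their classical limit

Build $M$ from a handlebody $H$ of genus $g\ge 1$ by attaching 2-handles along curves $c_1,\dots,c_g$, and then a ball. Put
$$F=\pi_1H,\quad Y=\operatorname{Hom}(F,G),\quad P=\mathbb C[Y],\quad O=P^G,\quad \Lambda=(P\otimes M_2)^G,$$
where $M_2$ is the algebra of $2\times2$ matrices. Each word $w\in F$ defines an element of $\Lambda$. We use three standard facts.

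**(F1)** [Pro] The algebra $O$ is generated by traces of words, and $\Lambda$ is spanned over $O$ by words. The equivariant $P$-valued bilinear forms on $M_2$ are spanned over $O$ by
$$(Z_1,Z_2)\mapsto\operatorname{tr}(Z_1u)\operatorname{tr}(Z_2v)\quad\text{and}\quad (Z_1,Z_2)\mapsto\operatorname{tr}(Z_1uZ_2v),\qquad u,v\in F.$$

**(F2)** [Pr, Bu, PS] Write $H$ as a thickened planar surface. Then $\mathcal A=S_R(H)$ is an algebra under stacking, and is free over $R$ on multicurves without trivial components. Sending a knot to minus its trace function gives $\mathcal A/h\mathcal A\cong O$. Likewise $S_R(N)/hS_R(N)\cong\mathbb C[\mathcal X(N)]$ for any 3-manifold $N$.

**(F3)** (Handle sliding, [Pr].) Divide $c_j$ into two arcs $c_j^\pm$, both running from $p_j$ to $q_j$, with the surface framing. Let $C_j$ be the skein module over $R$ of framed tangles in $H$ with endpoints $p_j,q_j$. Put $C=\bigoplus C_j$. Then $S_R(M)$ is the cokernel of
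$$d:C\to\mathcal A,\qquad dx=(x\cup c_j^-)-(x\cup c_j^+)\quad(x\in C_j).$$

Join each $q_j$ to the base point, and let $r_j\in F$ be the class of $(c_j^-)^{-1}c_j^+$. For a tangle $x\in C_j$, let $w\in F$ be the class of its arc followed by $c_j^-$. Define
$$\bar x=w\prod_K(-\operatorname{tr}K)\in\Lambda,$$
where $K$ runs over the closed components of $x$.

**Lemma 2.1.** *The map $x\mapsto\bar x$ induces an isomorphism $C_j/hC_j\cong\Lambda$.*

*Proof.* Move $p_j,q_j$ to one boundary circle of the planar surface and attach a band there. This adds a generator $t$ to $F$. Closing tangles through the band sends distinct crossingless diagrams without trivial circles to distinct basis multicurves. So the closure map is injective modulo $h$.

By (F2), the closure of $x$ reduces to $-\operatorname{tr}(\bar xt)$. This function determines $\bar x$, since $G$ spans $M_2$. Hence our map is well defined and injective. It is onto by (F1). ∎

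Let $Q=(P\otimes M_2)^g$, and write $X[j]$ for $X$ placed in the $j$-th summand. Define the equivariant $P$-linear map
$$s:Q\to P,\qquad s(X[j])=\operatorname{tr}\big(X(r_j-1)\big).$$
Its image $I$ is the ideal of the scheme $\operatorname{Hom}(\pi_1M,G)\subset Y$. By Lemma 2.1, $C/hC=Q^G$, and the reduction $\bar d$ of $d$ is the restriction of $s$ to $Q^G$.

There are three kinds of evident elements of $\ker s$.

**(a)** The elements $\delta_j=(1+r_j^{-1})[j]$.

**(b)** The Koszul elements $s(b)a-s(a)b$, for $a,b\in Q$.

**(c)** The elements coming from the 3-handle, defined as follows. Its boundary sphere contains $2g$ discs, the two sides of each 2-handle. Choose two poles on this sphere and cyclically ordered arcs $a_0,\dots,a_{2g}=a_0$ between them. Choose these so that they avoid the discs, and so that each bigon between $a_{k-1}$ and $a_k$ contains exactly one disc, belonging to the handle $j_k$.

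In that bigon, choose an arc between the poles which crosses the disc along a diameter from $p_{j_k}$ to $q_{j_k}$. Pushing the diameter to either side gives $a_{k-1}$ and $a_k$, up to isotopy. So the classes $w_k=a_0^{-1}a_k\in F$ satisfy
$$w_k=w_{k-1}\,u_k r_{j_k}^{\epsilon_k}u_k^{-1},\qquad w_0=w_{2g}=1,$$
where $\epsilon_k=\pm1$ and $u_k$ runs backwards along the last part of the chosen arc. Put $w_k'=w_{k-1}$ if $\epsilon_k=1$, and $w_k'=w_k$ otherwise. Define
$$\sigma:P\otimes M_2\to Q,\qquad \sigma(X)=\sum_k\epsilon_k\,(u_k^{-1}Xw'_ku_k)[j_k].$$
Then $s\sigma(X)=\sum_k\big(\operatorname{tr}(Xw_k)-\operatorname{tr}(Xw_{k-1})\big)=0$.

Let $Z\subset\ker s$ be the $P$-submodule generated by (a), (b) and the image of $\sigma$.

**Lemma 2.2.** *Every element of $Z^G$ is the reduction modulo $h$ of an element of $\ker d$.*

*Proof.* The module $Z$ is the image of an equivariant map from $P^g\oplus(Q\otimes_PQ)\oplus(P\otimes M_2)$. Taking invariants is exact. So by (F1), $Z^G$ is spanned by products of traces times the elements $\delta_j$, the elements $\sigma(w)$ with $w\in F$, and the elements
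$$\operatorname{tr}(v(r_j-1))\,u[i]-\operatorname{tr}(u(r_i-1))\,v[j],\qquad (u(r_j-1)v)[i]-(v(r_i-1)u)[j].\tag{2}$$
Each construction below allows an arbitrary extra link in the interior of $H$. This accounts for the products of traces.

(a) Let $x^\pm$ be $c_j^\pm$ pushed slightly into $H$, and let $U$ be the zero-framed unknot. Then $dx^-=U-c_j$ and $dx^+=c_j-U$. So $x^-+x^+$ lies in $\ker d$, and it reduces to $\delta_j$.

(b) Take a link that meets the 2-handles in exactly two diameters, one in handle $i$ and one in handle $j$. If $i=j$, place them at different heights. Let $x^{\bullet\pm}\in C_i$ be obtained by deleting the first diameter and pushing the second to the side $\pm$. Define $x^{\pm\bullet}\in C_j$ similarly. Then
$$d\,(x^{\bullet+}-x^{\bullet-}-x^{+\bullet}+x^{-\bullet})=0,$$
since each of the four resulting links occurs twice with opposite signs.

Choose the two arcs in $H$ to represent $u$ and $v$. If the diameters lie on different components, the reduction is minus the first element of (2). If they lie on one component and are coherently oriented, it is the second.

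(c) Take a tangle $x$ in $H$ ending at the poles, such that $x\cup a_0$ represents $w$. Sweep $a_0$ once around the sphere. This gives a loop of links in $M$ passing through all the links $L_k=x\cup a_k$. The loop is contractible, as one sees by shrinking the moving arcs to a diameter of the 3-handle. So a framing transported around it returns to itself.

By construction, $L_{k-1}-L_k=\epsilon_k\,dx_k$ for a tangle $x_k\in C_{j_k}$ with $\bar x_k=u_k^{-1}ww_k'u_k$. Hence $\sum\epsilon_kx_k$ lies in $\ker d$ and reduces to $\sigma(w)$. ∎

## 3. Syzygies at an isolated character

Fix an isolated character $\chi\in X(M)$, and let $\mathfrak m\subset O$ be its maximal ideal.

**Proposition 3.1.** *The module $\mathcal H=\ker s/Z$ satisfies $(\mathcal H^G)_{\mathfrak m}=0$.*

*Proof.* Let $\rho$ be a completely reducible representation with character $\chi$, and let $\mathfrak g=\mathfrak{sl}_2$.

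We may invert the invariant function $\prod_j(2+\operatorname{tr}r_j)$, which is nonzero at $\chi$. Then $Q$ is the direct sum of $P\otimes\mathfrak g^g$ and the span of the $\delta_j$. Divide by the latter. Now $s$ is a list of $3g$ generators of $I$, and $\sigma$ restricts to a map $P\otimes\mathfrak g\to P\otimes\mathfrak g^g$. The module $\mathcal H$ is a quotient of the first Koszul homology of $s$ modulo the image of this map.

Let $\varphi$ be a representation of $\pi_1M$ in $SL_2$ of a commutative $\mathbb C$-algebra. At $\varphi$, the map $\sigma$ specializes to
$$\sigma_\varphi(X)=\sum_k\epsilon_k\big(\operatorname{Ad}\varphi(u_k)^{-1}X\big)[j_k].$$
This is the cellular boundary of the 3-cell with coefficients in $\operatorname{ad}\varphi$. Poincaré duality therefore gives
$$\ker\sigma_\varphi=H_3(M;\operatorname{ad}\varphi)\cong H^0(M;\operatorname{ad}\varphi).\tag{3}$$
By Fox calculus, the whole cellular complex $C_3\to C_2\to C_1\to C_0$ of $M$ with coefficients in $\operatorname{ad}\rho$ is
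$$\mathfrak g\xrightarrow{\ \sigma_\rho\ }\mathfrak g^g\xrightarrow{\ Ds\ }T^*_\rho Y\longrightarrow\mathfrak g^*.\tag{4}$$
Here $D$ denotes the differential of a function at $\rho$, and the last map is dual to infinitesimal conjugation.

If $\rho$ is reducible, then $b_1(M)=0$. Otherwise $\chi$ would lie in a positive-dimensional family of abelian characters.

**Case 1: $\rho$ is central or irreducible.** If $\rho$ is central, the last map of (4) is zero and $H_1(M;\mathfrak g)=0$. So $Ds$ is an isomorphism, and $s$ is a regular sequence at $\rho$.

If $\rho$ is irreducible, then $\sigma_\rho$ is injective by (3). Near $\rho$, the image of $\sigma$ is thus a free summand of rank 3 on which $s$ vanishes. The remaining $3g-3$ equations cut out, set-theoretically, the 3-dimensional orbit of $\rho$ in the smooth $3g$-dimensional variety $Y$. So they form a regular sequence.

In both situations $\mathcal H_\rho=0$. The support of $\mathcal H$ is then a closed invariant set missing the closed orbit of $\rho$. Its image in $\operatorname{Spec}O$ is closed and misses $\chi$, as required.

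**Case 2: $\rho$ is diagonal and not central.** The stabilizer of $\rho$ is the diagonal torus $T$. We have $\operatorname{ad}\rho=\mathbb C\oplus L\oplus L^{-1}$, where $L$ is a nontrivial rank one local system of finite order. By complex conjugation, $H^1(M;L)$ and $H^1(M;L^{-1})$ have the same dimension $r$.

Grade by the weights of $T/\{\pm1\}$. Then $H_1(M;\operatorname{ad}\rho)$ and $H_2(M;\operatorname{ad}\rho)$ have dimension $r$ in each of the degrees $\pm1$, and vanish in other degrees. Let $\eta_0,\eta_+,\eta_-$ be a weight basis of $\mathfrak g$. The kernel of $\sigma_\rho$ is spanned by $\eta_0$.

*Step 1: reduction to $2r$ equations.* Luna's theorem [Lu] gives a smooth affine $T$-invariant slice $Y'$ through $\rho$, whose tangent space is complementary to that of the orbit. The map $Y'/\!/T\to Y/\!/G$ is étale, and its pullback to $Y$ is $G\times_TY'$. It therefore suffices to restrict to $Y'$ and prove vanishing in degree zero, after inverting the $T$-invariant functions that are nonzero at $\rho$.

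Let $B'$ be this localization of $\mathbb C[Y']$. The ideal $\mathfrak n'$ of $\rho$ is its unique maximal homogeneous ideal. So the graded Nakayama lemma holds, and exactness of graded complexes can be checked at $\mathfrak n'$ [BH, §1.5].

By (4), the module $B'\otimes\mathfrak g^g$ has a homogeneous basis
$$\sigma(\eta_+),\ \sigma(\eta_-),\ f_1,\dots,f_b,\ e_1,\dots,e_{2r},$$
such that the differentials $Ds(f_i)$ are linearly independent and $s(e_i)\in\mathfrak n'^2$. Put $B=B'/(s(f_1),\dots,s(f_b))$, with maximal homogeneous ideal $\mathfrak n$. This ring is regular at $\mathfrak n$, and $\mathfrak n/\mathfrak n^2\cong H_1(M;\operatorname{ad}\rho)$.

Let $\mathcal K=B\otimes\bigwedge(e_1,\dots,e_{2r})$ be the Koszul complex with $\partial e_i=s(e_i)$. Write
$$\sigma(\eta_0)=\alpha_+\sigma(\eta_+)+\alpha_-\sigma(\eta_-)+\sum\beta_if_i+\sum\xi_ie_i.\tag{5}$$
All coefficients lie in $\mathfrak n'$. The element $\xi=\sum\xi_ie_i$ is a cycle of degree zero in $\mathcal K_1$. Since the $s(f_i)$ form a regular sequence, it suffices to prove that
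$$H_1(\mathcal K)_0=B_0\cdot[\xi].\tag{6}$$
This is trivial if $r=0$, so assume $r\ge1$.

*Step 2: the $\xi_i$ generate $\mathfrak n$.* Otherwise, some nonzero tangent vector $v$ to $\operatorname{Spec}B$ at $\rho$ is annihilated by all $D\xi_i$. Since $s(e_i)\in\mathfrak n'^2$, this vector is a representation $\varphi$ of $\pi_1M$ over $\mathbb C[t]/t^2$.

Applying $s$ to (5) gives $\sum\beta_is(f_i)\in\mathfrak n'^3$. So $\sum D\beta_i\cdot Ds(f_i)=0$ as a quadratic form. Contract with $v$, and use $Ds(f_i)(v)=0$ and the independence of the $Ds(f_i)$. This gives $D\beta_i(v)=0$ for all $i$.

Hence $\sigma_\varphi$ kills $\eta_0-\alpha_+\eta_+-\alpha_-\eta_-$, an element not annihilated by $t$. By (3), $\varphi$ commutes with an element of $\mathfrak g\otimes\mathbb C[t]/t^2$ that is nonzero modulo $t$. Its reduction must be a multiple of $\eta_0$. After conjugation by an element of $1+t\mathfrak g$, this element is diagonal, and therefore so is $\varphi$. As $H^1(M;\mathbb C)=0$, the conjugated representation equals $\rho$. So $v$ is tangent to the orbit, a contradiction.

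We may therefore rename the $\xi_i$ as $x_1,\dots,x_r$, of degree $1$, and $y_1,\dots,y_r$, of degree $-1$. They form a regular system of parameters. Since $\deg e_i=-\deg\xi_i$, the basis elements of $\mathcal K_j$ have degrees strictly between $-r$ and $r$ whenever $j\neq r$.

*Step 3: $H_j(\mathcal K)_0=0$ for $j\ge2$.* Put $\mathfrak x=(x_1,\dots,x_r)$ and $\mathfrak y=(y_1,\dots,y_r)$. Since $\chi$ is isolated, the local ring $(B/IB)_0$ is Artinian. So a power of each $x_ay_b$ lies in $IB$, and hence kills $H_*(\mathcal K)$. Thus $\mathcal K\simeq R\Gamma_{\mathfrak x\mathfrak y}\mathcal K$, where $R\Gamma$ denotes local cohomology.

The ideals $\mathfrak x$, $\mathfrak y$ and $\mathfrak x+\mathfrak y=\mathfrak n$ are generated by regular sequences of lengths $r$, $r$ and $2r$. The Mayer–Vietoris triangle for local cohomology therefore gives an exact sequence
$$H_{j+r}\big(\mathcal K\otimes H^r_{\mathfrak x}(B)\big)\oplus H_{j+r}\big(\mathcal K\otimes H^r_{\mathfrak y}(B)\big)\to H_j(\mathcal K)\to H_{j+2r-1}\big(\mathcal K\otimes H^{2r}_{\mathfrak n}(B)\big).$$
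The right term vanishes for $j\ge2$, because $\mathcal K$ has length $2r$.

The maximal homogeneous ideal of $B/\mathfrak x$ is generated by the $y_i$. By Krull's intersection theorem, $B/\mathfrak x$ lives in degrees $\le0$. The module $H^r_{\mathfrak x}(B)$ has an exhaustive filtration with quotients $x_1^{-a_1}\cdots x_r^{-a_r}\,B/\mathfrak x$, where all $a_i\ge1$. So it lives in degrees $\le-r$. Symmetrically, $H^r_{\mathfrak y}(B)$ lives in degrees $\ge r$. By the last sentence of Step 2, the left term vanishes in degree zero.

*Step 4: proof of (6).* Work in degree zero. Exterior multiplication by $\xi$ anticommutes with $\partial$. It is exact at $\mathcal K_j$ for $j<2r$, since the $\xi_i$ form a regular sequence. We show by descending induction on odd $j$ that
$$z\in\mathcal K_j,\quad \partial(\xi z)=0\quad\Longrightarrow\quad z\in\partial\mathcal K_{j+1}+\xi\mathcal K_{j-1}.$$

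This is trivial for $j>2r$. For $j<2r$, Step 3 gives $\xi z=\partial z'$, and then $\partial(\xi z')=-\xi\xi z=0$. By induction, $z'=\partial a+\xi w$. Thus $\xi(z+\partial w)=0$, so $z+\partial w\in\xi\mathcal K_{j-1}$. The case $j=1$, applied to cycles $z$, gives (6). ∎

## 4. Proof of Theorem A

Keep $\chi$ and $\mathfrak m$ as above. Let $\mathfrak M\subset\mathcal A$ be the preimage of $\mathfrak m$. It is a two-sided ideal containing $h$. We show that the $\mathfrak M$-adic completion of $S_R(M)$ has no $h$-torsion.

The first lemma is an instance of the standard noncommutative Artin–Rees argument [MR, §4.2].

**Lemma 4.1.** *For every $k$ there is an $n$ such that $hu\in\mathfrak M^n$ implies $u\in\mathfrak M^k$, for $u\in\mathcal A$.*

*Proof.* Choose a left ideal $J$ maximal subject to $J\cap h\mathcal A=h\mathfrak M^k$, and put $N=\mathcal A/J$. Every nonzero submodule of $N$ meets $h\mathcal A/h\mathfrak M^k$, and so contains a nonzero element killed by $\mathfrak M$. Also $h^{k+1}N=0$, so $N$ is Noetherian because $O$ is.

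The kernel $N_1$ of $h$ on $N$ is therefore a finitely generated $O$-module with no associated prime other than $\mathfrak m$. So $\mathfrak m^aN_1=0$ for some $a$. Multiplication by $h^i$ embeds $\ker h^{i+1}/\ker h^i$ in $N_1$. Hence $\mathfrak M^n\subset J$ for $n=a(k+1)$.

If $hu\in\mathfrak M^n$, then $hu\in h\mathfrak M^k$. We can cancel $h$ because $\mathcal A$ is free over $R$. ∎

The next argument is modelled on the filtrations of skein algebras at the trivial character, as in [Ts].

**Lemma 4.2.** *Every element of $\mathfrak m^{2n}Q^G$ has a lift $y\in C$ with $dy\in\mathfrak M^n$.*

*Proof.* A *marked* closed component $K$ of a link or tangle will stand for the combination $K+\chi(K)\emptyset$, expanded multilinearly. The reductions of marked knots generate $\mathfrak m$. So we can take $y$ to be a combination of tangles with $2n$ marked components. Then $dy$ is a combination of links with $2n$ marked components.

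We show by induction that a link with $b$ marked components lies in $\mathfrak M^{\lceil b/2\rceil}$. Choose a marked component $K$, and change crossings until it lies above all other components. A crossing change between $K$ and $K'$ affects only those terms of the expansion in which both are present. It changes the total by
$$\pm(A-A^{-1})(L_0-L_\infty),$$
where $L_0$ and $L_\infty$ have at least $b-2$ marked components. This lies in $\mathfrak M^{\lceil b/2\rceil}$ by induction, since $h$ divides $A-A^{-1}$.

Once $K$ is on top, the skein is the product of $K+\chi(K)\emptyset\in\mathfrak M$ with a link having $b-1$ marked components. Induction applies again. ∎

**Lemma 4.3.** *For every $k$ there is an $n$ such that $hu\in dC+\mathfrak M^n$ implies $u\in dC+\mathfrak M^k$.*

*Proof.* Let $n_1$ be the integer given by Lemma 4.1. By the commutative Artin–Rees lemma, choose $n\ge n_1$ with
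$$\bar d(Q^G)\cap\mathfrak m^n\subset\bar d(\mathfrak m^{2n_1}Q^G).$$
Suppose $hu-dy\in\mathfrak M^n$. Then $\bar d\bar y\in\mathfrak m^n$, so $\bar y\in\ker\bar d+\mathfrak m^{2n_1}Q^G$.

Since $\ker\bar d/Z^G=\mathcal H^G$, Proposition 3.1 gives $\ker\bar d\subset Z^G+\mathfrak m^{2n_1}Q^G$. By Lemmas 2.1, 2.2 and 4.2, we can write
$$y=y_0+y_1+hy_2,\qquad dy_0=0,\quad dy_1\in\mathfrak M^{n_1}.$$
Thus $h(u-dy_2)\in\mathfrak M^{n_1}$, and Lemma 4.1 gives $u-dy_2\in\mathfrak M^k$. ∎

*Proof of Theorem A.* Put
$$\widehat S_\chi=\varprojlim_n\ \mathcal A/(dC+\mathfrak M^n).$$
The $n$-th term is a finite-dimensional module over $\mathbb C[h]/h^n$. Its quotient by $h$ is $\mathbb C[\mathcal X(M)]/\mathfrak m^n$, which equals $\mathcal O_\chi$ for large $n$. Inverse limits of finite-dimensional spaces are exact. Together with Nakayama's lemma at each level, this shows that $\widehat S_\chi$ is finitely generated over $\mathbb C[[h]]$ and that $\widehat S_\chi/h\widehat S_\chi=\mathcal O_\chi$.

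By Lemma 4.3, $\widehat S_\chi$ has no $h$-torsion. It is therefore free of rank $m_\chi$.

Summing over the isolated characters gives an $R$-linear map
$$S_R(M)\to\bigoplus_\chi\widehat S_\chi$$
to a free $\mathbb C[[h]]$-module. Modulo $h$, it is the surjection $\mathbb C[\mathcal X(M)]\to\bigoplus\mathcal O_\chi$. Links that are independent in $\bigoplus\mathcal O_\chi$ map to part of a $\mathbb C[[h]]$-basis. They are thus independent over $R$, and hence independent in $S(M)$. Since links span $\mathbb C[\mathcal X(M)]$, we can choose $\sum m_\chi$ such links. ∎

*Proof of the Corollary.* The holonomy of $M$ has $|H^1(M;\mathbb Z/2)|$ lifts to $G$. Their characters are distinct, because no element has trace zero. The complex conjugate characters are different from all of these, because the invariant trace field is not real. All these characters are isolated by Weil's local rigidity theorem. ∎

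## 5. The surgery formula

In this section the ground field is $\mathbb C(A)$. Let $\mathcal T$ be the quantum torus with basis $U_\alpha$, $\alpha\in\Gamma$, and product $U_\alpha U_\beta=A^{\alpha\cdot\beta}U_{\alpha+\beta}$. Let $\theta$ be the involution $U_\alpha\mapsto U_{-\alpha}$. We use the following known results.

* The skein algebra of $\partial E$ is $\mathcal T^\theta$, and a simple closed curve $\gamma$ corresponds to $U_\gamma+U_{-\gamma}$ [FG]. Two curves meeting once generate this algebra over $\mathbb C(A)$ [BP].
* The $\mathcal T^\theta$-module $S(E)$ is finitely generated [JR, Theorem 1.1], and each of its elements has nonzero annihilator [BD, Corollary 1.7]. For two-bridge knots, both facts already follow from Lê's theorem that $S_R(E)$ is free of finite rank over the polynomial ring on the meridian [Le, Theorem 2].
* The ring $\mathcal T$ is a hereditary Noetherian domain. Its finitely generated projective modules are stably free, and its finitely generated torsion modules have finite length [MR, §§5.7, 7.11, 12.3].

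### Dehn filling as a tensor product

Let $V_\gamma$ be the skein module of the solid torus with meridian $\gamma$, as a right $\mathcal T^\theta$-module. The next lemma is related to the description of the skein category of the torus in [GJV]. We give a direct proof.

**Lemma 5.1.** $S(E(\gamma))\cong V_\gamma\otimes_{\mathcal T^\theta}S(E)$.

*Proof.* Consider the skein algebra of tangles in $T^2\times[0,1]$ with two endpoints at each end. Let $\mathcal B$ be its quotient by the ideal spanned by tangles that miss some level torus. We claim that $\mathcal B=0$.

Frame two-strand braids by a constant vector field on $T^2$. The half twist $\omega$ becomes the scalar $A^{\pm1}$ in $\mathcal B$. The ordered configuration space of two points is $T^2\times(T^2\setminus\{0\})$, with coordinates $(z_1,z_2-z_1)$. Let $a,b$ be standard generators of the fundamental group of the second factor. Their commutator is conjugate to $\omega^{\pm2}$, so $ab=A^{\pm2}ba$ in $\mathcal B$.

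Let $z$ be the central pure braid that translates both points in the direction of $a$. Modulo the normal closure of $\omega^2$, the pure braid group is $\pi_1(T^2\times T^2)$, and there $\omega a\omega^{-1}a=z$. So in $\mathcal B$, the element $a^2$ is a scalar multiple of $z$ and commutes with $b$. Hence $A^4-1=0$ in $\mathcal B$, which proves the claim.

Write $V_\gamma=\mathcal T^\theta/J$. By handle sliding, the kernel of the surjection $S(E)\to S(E(\gamma))$ is spanned by elements $dx$ as in (F3), where $x$ is a tangle with two ends on $\gamma$. By the claim, $x$ is a combination of products $y\cdot w$, with $y$ a tangle in a collar of $\partial E$ and $w$ a link outside that collar. Then $d(y\cdot w)=(dy)\cdot w$, and $dy\in J$. So the kernel is contained in $J\cdot S(E)$. The reverse inclusion is clear. ∎

Following Berest and Samuelson [BS], we pass to the crossed product $\mathcal D=\mathcal T\rtimes\langle\theta\rangle$. With $\mathbf e=(1+\theta)/2$, we have $\mathbf e\mathcal D\mathbf e\cong\mathcal T^\theta$. Put
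$$W=\mathcal D\mathbf e\otimes_{\mathcal T^\theta}S(E).$$
Then $W^\theta=S(E)$, and $W$ is a finitely generated torsion $\mathcal T$-module.

Choose $\delta\in\Gamma$ with $\gamma\cdot\delta=1$. Let $V$ be the right $\mathcal D$-module with basis $v_n$, $n\in\mathbb Z$, and action
$$v_nU_\gamma=-A^{-2n}v_n,\qquad v_nU_\delta=v_{n+1},\qquad v_n\theta=-v_{-n}.$$
As a $\mathcal T$-module, $V=\mathcal T/(U_\gamma+1)\mathcal T$.

The module $V_\gamma$ has the Chebyshev basis $z_n$, $n\ge1$, where $z_0=0$, $z_1=\emptyset$ and $z_n\cdot\delta=z_{n+1}+z_{n-1}$. The meridian acts on $z_n$ by $-A^{2n}-A^{-2n}$. Thus $z_n\mapsto v_n-v_{-n}$ is an isomorphism $V_\gamma\cong V\mathbf e$ of $\mathcal T^\theta$-modules. Lemma 5.1 becomes
$$S(E(\gamma))\cong V\otimes_{\mathcal D}W.$$

### Proof of Theorem B

Fix, independently of $\gamma$, an exact sequence of $\mathcal D$-modules
$$0\to W_1\to W_0\to W\to0$$
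with $W_0$ free of finite rank. Over $\mathcal T$, the modules $W_0$ and $W_1$ are finitely generated projective of equal rank. The induced map
$$\Phi:V\otimes_{\mathcal T}W_1\to V\otimes_{\mathcal T}W_0$$
commutes with the involutions $\Theta(v\otimes w)=v\theta\otimes\theta w$. We have $(\operatorname{coker}\Phi)^\Theta\cong S(E(\gamma))$. Define $\kappa(\gamma)=\dim(\ker\Phi)^\Theta$.

We will see that $\Phi$ is Fredholm, meaning that its kernel and cokernel are finite-dimensional. It follows that
$$\dim S(E(\gamma))-\kappa(\gamma)=\tfrac12\operatorname{ind}\Phi+\tfrac12\mathcal L,\tag{7}$$
where
$$\operatorname{ind}\Phi=\dim\operatorname{coker}\Phi-\dim\ker\Phi,\qquad \mathcal L=\operatorname{tr}(\Theta|\operatorname{coker}\Phi)-\operatorname{tr}(\Theta|\ker\Phi).$$

Add the same free $\mathcal T$-module to $W_0$ and $W_1$ so that both become free, of rank $N$. Extend the map by the identity and $\theta$ by zero. This changes neither $\operatorname{ind}\Phi$ nor $\mathcal L$. Now $\Phi$ acts on $V^N$ by a square matrix over $\mathcal T$ that is invertible over the skew field of fractions. The two operators $\Theta$ take the form $\Theta_i(v)=(v\theta)Z_i$, for matrices $Z_0,Z_1$ over $\mathcal T$. None of these three matrices depends on $\gamma$.

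**The index.** This is a Newton polygon computation of the kind familiar for $q$-difference operators [Sa]. For $0\ne f\in\mathcal T$, let $a$ and $b$ be the minimum and maximum of $\gamma\cdot\alpha$ over the support of $f$. Then
$$v_nf=\sum_{k=a}^bp_k(A^{2n})\,v_{n+k}$$
for Laurent polynomials $p_k$, with $p_a,p_b\neq0$. The extreme coefficients vanish for only finitely many $n$. After a finite-rank change they never vanish, and the operator is then injective with cokernel of dimension $b-a$. So $f$ is Fredholm of index $b-a$. As a function of $\gamma$, this width extends to a piecewise linear seminorm on $\Gamma\otimes\mathbb R$.

By the Ore condition, Gaussian elimination makes the matrix of $\Phi$ triangular with nonzero diagonal. The elimination multiplies it by permutation matrices and by triangular matrices over $\mathcal T$ with nonzero diagonal, all independent of $\gamma$. Each such triangular matrix is Fredholm, with index the sum of the widths of its diagonal entries.

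Hence $\Phi$ is Fredholm, and its index is a fixed integer combination of width functions. Define $\nu$ to be half of this combination.

**The trace.** Let $\pi$ be the coordinate projection of $V^N$ onto the span of the basis vectors with $n>0$. Call an operator $X$ *even* if $X\pi-\pi X$ has finite rank. Call it *odd* if $\pi X\pi$ and $(1-\pi)X(1-\pi)$ have finite rank. For odd $X$, let $\operatorname{Tr}X$ be the sum of the traces of these two blocks.

If $X$ is odd and $X'$ is even, then $XX'$ and $X'X$ are odd and have the same $\operatorname{Tr}$. Indeed, each of the four block products involved has a factor of finite rank.

The operator $\Phi$ is even, and $\Theta_0,\Theta_1$ are odd. Choose $\Psi$ so that $1-\Psi\Phi$ is a projection onto $\ker\Phi$, and $1-\Phi\Psi$ is a projection with kernel $\operatorname{im}\Phi$. Then $\Psi$ is even, since it is inverse to $\Phi$ modulo finite-rank operators. Using $\Theta_0\Phi=\Phi\Theta_1$, we get
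$$\mathcal L=\operatorname{Tr}\big(\Theta_0(1-\Phi\Psi)\big)-\operatorname{Tr}\big(\Theta_1(1-\Psi\Phi)\big)=\operatorname{Tr}\Theta_0-\operatorname{Tr}\Theta_1 .$$
This is a linear combination, with coefficients independent of $\gamma$, of the numbers $\operatorname{Tr}(v\mapsto v\theta U_\alpha)$.

For $\alpha=k\gamma+l\delta$, we have
$$v_n\theta U_\alpha=-(-1)^kA^{k(2n-l)}\,v_{l-n}.$$
So this trace is $-1$ if $\alpha\equiv0$ modulo $2\Gamma$, is $1$ if $\alpha\equiv\gamma$, and is $0$ otherwise. Hence $\mathcal L$ depends only on $\gamma$ modulo 2. Put $c=\mathcal L/2$. Then (7) is the formula of Theorem B.

**The excess term.** We have $\ker\Phi=\operatorname{Tor}_1^{\mathcal T}(V,W)$. Compute this using the resolution
$$0\to\mathcal T\xrightarrow{\ U_\gamma+1\ }\mathcal T\to V\to0 .$$
It is equivariant if $\theta$ acts by $f\mapsto-U_{-\gamma}\theta(f)$ on the first copy of $\mathcal T$, and by $f\mapsto-\theta(f)$ on the second. Thus $\ker\Phi$ is the kernel of $U_\gamma+1$ on $W$, and $\Theta$ acts there as $-U_{-\gamma}\theta=\theta$. Consequently
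$$\kappa(\gamma)=\dim\{w\in W^\theta:U_\gamma w=-w\}\le\dim\{w\in S(E):\gamma\cdot w=-2w\}.$$

Finally, suppose $U_\gamma w=-w$ with $w\ne0$. Then $\mathcal Tw$ has the basis $U_{n\delta}w$, consisting of eigenvectors of $U_\gamma$ with distinct eigenvalues. So it is a simple submodule of $W$. For primitive $\gamma'\neq\pm\gamma$, the operator $U_{\gamma'}$ shifts this basis and has no eigenvector in $\mathcal Tw$. Different slopes therefore give non-isomorphic simple submodules. Since $W$ has finite length, only finitely many slopes have $\kappa(\gamma)\neq0$. ∎

## 6. The figure-eight knot

Let $E$ be the figure-eight knot exterior. We use these facts, recorded in [DKS, §6.1]. The scheme $\mathcal X(E)$ is reduced. It has two irreducible components, the abelian curve and a curve containing the holonomy character. Every irreducible representation is conjugate to one that sends the two standard meridional generators to
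$$\begin{pmatrix}\mu&1\\0&\mu^{-1}\end{pmatrix},\quad\begin{pmatrix}\mu&0\\ \tau&\mu^{-1}\end{pmatrix},\qquad\text{where}\quad \tau^2+(3-\mu^2-\mu^{-2})(1-\tau)=0.\tag{8}$$
These representations are irreducible for $\tau\neq0$. The longitude eigenvalue $\lambda$ corresponding to $\mu$ satisfies
$$\tau(\lambda+\mu^2)=(\mu^2-1)(1-\lambda).\tag{9}$$

**Proposition 6.1.** *For all coprime $p,q$ with $p\ne0$,*
$$\dim S(E(p/q))=\max(|p|,4|q|)+\frac{|p|}2+\begin{cases}1&p\text{ even},\\-\frac12&p\text{ odd}.\end{cases}\tag{10}$$

*Proof.* By [DKS, Theorem 1.4(a)], formula (10) holds for all but finitely many slopes. Compare it with Theorem B along a sequence of primitive vectors tending to infinity, with directions converging to any given direction. Divide by length and use the continuity of $\nu$. This gives
$$\nu(p,q)=\max(|p|,4|q|)+|p|/2$$
on all of $\mathbb R^2$. Each nonzero class modulo 2 contains infinitely many slopes, so $c$ is the last term of (10).

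It remains to show that $\kappa(\gamma)=0$ when $p\ne0$. Suppose $\gamma\cdot w=-2w$ with $0\neq w\in S(E)$. Since $S_R(E)$ is free over $R$ [Le], we can rescale $w$ so that it lies in $S_R(E)$ and has nonzero reduction $\bar w\in\mathbb C[\mathcal X(E)]$. Then $(\operatorname{tr}\gamma-2)\bar w=0$.

The function $\operatorname{tr}\gamma$ is nonconstant on the abelian component, since $p\neq0$. It is nonconstant on the holonomy component by [CGLS, Proposition 1.1.1]. So $\operatorname{tr}\gamma-2$ is not a zero divisor in the reduced ring $\mathbb C[\mathcal X(E)]$, a contradiction. ∎

*Proof of Theorem C.* Let $M=E(4/1)$. Proposition 6.1 gives $\dim S(M)=4+2+1=7$.

*Irreducible characters.* Put $u=\mu^2$ and $w=1-\tau$. Equation (8) shows that $w$ is invertible, and it becomes
$$u+u^{-1}=w+w^{-1}+1,\qquad\text{equivalently}\qquad (u-w)(uw-1)=uw .$$
So $u-w$ is invertible, and (9) gives $\lambda=(uw-1)/(u-w)$. Therefore
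$$\lambda-u^2=\frac{u(u+1)\,(w+1-u-u^{-1})}{u-w}=-\frac{u}{w(u-w)}\,(u+1).$$
The symmetry $w\mapsto w^{-1}$ inverts $\lambda$. So for either orientation of the longitude, the filling equation $\mu^4\lambda^{\pm1}=1$ cuts out the subscheme
$$\mu^2+1=0,\qquad w^2+3w+1=0 .$$
This consists of four reduced points. At each of them the meridian has distinct eigenvalues, so the eigenvalue equation implies that the representation factors through $\pi_1M$.

Near these points, the curve (8) is an étale double cover of its image in $\mathcal X(E)$, with deck transformation $\mu\mapsto\mu^{-1}$. The pullback of $\mathcal X(M)$ is defined there by the matrix filling relation, which includes the eigenvalue equation. Hence $\mathcal X(M)$ has exactly two irreducible characters, and both are reduced. Equivalently, $H^1(M;\operatorname{ad}\rho)=0$ at both.

*Abelian characters.* Since $H_1(M)=\mathbb Z/4$, there are three abelian characters. Two are central, and the third has $\mu=\pm i$. At the central ones, $H^1(M;\operatorname{ad}\rho)=0$ because $b_1(M)=0$.

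At the third, $\operatorname{ad}\rho=\mathbb C\oplus L\oplus L$, where the meridian acts on $L$ by $-1$. The Alexander polynomial $t^2-3t+1$ does not vanish at $-1$. So $H^1(M;L)\subset H^1(E;L)=0$, and again $H^1(M;\operatorname{ad}\rho)=0$.

*The representation scheme.* By Weil's rigidity criterion, the five closed orbits are open and reduced in $\operatorname{Hom}(\pi_1M,G)$. Every orbit has a closed orbit in its closure, so there are no other orbits. Thus, as a scheme,
$$\operatorname{Hom}(\pi_1M,G)=\mathrm{pt}\ \sqcup\ \mathrm{pt}\ \sqcup\ G/T\ \sqcup\ PSL_2(\mathbb C)\ \sqcup\ PSL_2(\mathbb C).$$
In particular, $\mathbb C[\mathcal X(M)]=\mathbb C^5$.

*Floer homology.* The group $HP^*_\#(M)$ is the hypercohomology of a perverse sheaf on this scheme. Since the scheme is smooth, [AM, Theorem 1.4] shows that on a component of complex dimension $k$, the sheaf is a rank one local system placed in degree $-k$. That component contributes its $k$-th twisted cohomology group to $HP^0_\#(M)$.

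Each component is homotopy equivalent to a closed connected real $k$-manifold: a point, $S^2$ or $\mathbb{RP}^3$. So each contributes rank at most one, and $\operatorname{rank}HP^0_\#(M)\le5$. ∎

**Remarks.**

1. Suppose $X(M)$ is finite and $S_R(M)$ is the direct sum of a free module and a torsion module. Reducing modulo $h$ gives $\dim S(M)\le\dim\mathbb C[\mathcal X(M)]$, so Theorem A gives equality. The skein module in Theorem C therefore has no such decomposition.

2. The gap can be arbitrarily large. The dimension of $S$ is multiplicative under connected sum [Pr2]. Summing the manifold of Theorem C with $k$ copies of $\mathbb{RP}^3$ gives dimension $7\cdot2^k$, while the character scheme consists of $5\cdot2^k$ reduced points.

3. The manifold of Theorem C is irreducible and toroidal. This paper does not decide whether equality holds in Theorem A for all irreducible non-Haken manifolds.

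## References

[AM] M. Abouzaid, C. Manolescu, *A sheaf-theoretic model for SL(2,ℂ) Floer homology*, J. Eur. Math. Soc. 22 (2020).

[Be] G. Belletti, *Dimension bounds on skein modules*, arXiv:2611.40393.

[BD] G. Belletti, R. Detcherry, *An effective proof of finiteness for Kauffman bracket skein modules*, preprint (2025).

[BS] Y. Berest, P. Samuelson, *Double affine Hecke algebras and generalized Jones polynomials*, Compos. Math. 152 (2016).

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay Rings*, Cambridge University Press, 1993.

[Bu] D. Bullock, *Rings of SL₂(ℂ)-characters and the Kauffman bracket skein module*, Comment. Math. Helv. 72 (1997).

[BP] D. Bullock, J. Przytycki, *Multiplicative structure of Kauffman bracket skein module quantizations*, Proc. Amer. Math. Soc. 128 (2000).

[CGLS] M. Culler, C. Gordon, J. Luecke, P. Shalen, *Dehn surgery on knots*, Ann. of Math. 125 (1987).

[DKS] R. Detcherry, E. Kalfagianni, A. Sikora, *Kauffman bracket skein modules of small 3-manifolds*, Adv. Math. 467 (2025), arXiv:2305.16188.

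[DKS2] R. Detcherry, E. Kalfagianni, A. Sikora, *Skein modules and character varieties of Seifert manifolds*, arXiv:2405.18557.

[FFK] M. Farajzadeh-Tehrani, C. Frohman, J. Kania-Bartoszyńska, *The Kauffman bracket skein module at an irreducible representation*, arXiv:2402.17037.

[FG] C. Frohman, R. Gelca, *Skein modules and the noncommutative torus*, Trans. Amer. Math. Soc. 352 (2000).

[GJS] S. Gunningham, D. Jordan, P. Safronov, *The finiteness conjecture for skein modules*, Invent. Math. 232 (2023).

[GJV] S. Gunningham, D. Jordan, M. Vazirani, *Skeins on tori*, arXiv:2409.05613.

[GS] S. Gunningham, P. Safronov, *Deformation quantization and perverse sheaves*, arXiv:2312.07595.

[JR] D. Jordan, I. Romaidis, *Finiteness and holonomicity of skein modules*, arXiv:2509.22313.

[Ki] E. Kitaeff, *Dimension of the skein module of a Dehn filling*, arXiv:2512.05570.

[Le] T. Lê, *The colored Jones polynomial and the A-polynomial of knots*, Adv. Math. 207 (2006).

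[Lu] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).

[MR] J. McConnell, J. Robson, *Noncommutative Noetherian Rings*, Amer. Math. Soc., 2001.

[Pro] C. Procesi, *The invariant theory of n×n matrices*, Adv. Math. 19 (1976).

[Pr] J. Przytycki, *Fundamentals of Kauffman bracket skein modules*, Kobe J. Math. 16 (1999).

[Pr2] J. Przytycki, *Kauffman bracket skein module of a connected sum of 3-manifolds*, Manuscripta Math. 101 (2000).

[PS] J. Przytycki, A. Sikora, *On skein algebras and Sl₂(ℂ)-character varieties*, Topology 39 (2000).

[Sa] C. Sabbah, *Systèmes holonomes d'équations aux q-différences*, in *D-modules and Microlocal Geometry*, de Gruyter, 1993.

[Ts] S. Tsuji, *Dehn twists on Kauffman bracket skein algebras*, Kodai Math. J. 41 (2018).
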